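\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\bW{{\mathbf W}}
\def\bE{{\mathbf E}}
\def\bB{{\mathbf B}}
\def\ba{{\mathbf a}}
\def\bz{{\boldsymbol\zeta}}
\def\fg{{\mathfrak g}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\cD{{\mathcal D}}
\def\cR{{\mathcal R}}
\def\cO{{\mathcal O}}
\def\fin{{\begin{flushright}\it Q.E.D.\end{flushright}}}

\begin{document}

\title{On the nonlinear stability of the Minkowski brane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the future nonlinear stability of the Randall--Sundrum model, that is, of the Minkowski brane in a five-dimensional Anti-de Sitter bulk, for the Einstein equations without symmetry. The data are small perturbations in a Sobolev space, given on a hyperboloidal slice that crosses the Poincar\'e horizon. The solution is global in the causal past of the brane and remains smooth across the horizon. The brane is future geodesically complete, and the metric tends to the Randall--Sundrum metric. The Ricci tensor of the brane gains almost two powers of the proper time over the decay rate of a free graviton, so four-dimensional Einstein gravity is recovered at the nonlinear level.
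\end{abstract}

\maketitle

\section{Introduction}

A vacuum brane of critical tension is the time-like boundary $(\mathcal B,h)$ of a $(1+4)$-dimensional Lorentzian manifold $(\mathcal M,g)$ that satisfies
\begin{equation}\label{ein}
Ric(g)=-4g\quad\text{in }\mathcal M,
\end{equation}
\begin{equation}\label{bc}
\nabla_U\mathsf n=-U\quad\text{for all }U\text{ tangent to }\mathcal B.
\end{equation}
Here $\mathsf n$ is the inward unit normal and the signature is $(-++++)$. Condition (\ref{bc}) is the Israel junction condition for a $\mathbb Z_2$-symmetric wall. The fundamental solution is the model of Randall and Sundrum \cite{RS},
$$
g_0=z^{-2}\left(-dt^2+d\mathbf x^2+dz^2\right),\quad (t,\mathbf x)\in\RR^{1+3},\quad z\geq1,
$$
whose boundary $z=1$ is Minkowski space. Bachelot developed the linear theory of the gravitational fluctuations of this brane in \cite{B1}, where he singled out its nonlinear stability as a major open problem. For a De Sitter brane he proved in \cite{B2} that, in the causal past of the brane, a linear fluctuation is asymptotic to a massless graviton. In that case a mass gap separates the graviton from the Kaluza--Klein tower. For the Minkowski brane there is no gap, and the horizon is degenerate. In this work we prove the future stability of the Minkowski brane for the full system (\ref{ein}), (\ref{bc}).

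The geometry is best seen in the following coordinates. For $t>|\mathbf x|$ we write $-dt^2+d\mathbf x^2=-d\sigma^2+\sigma^2\fg_0$, where $(\HH,\fg_0)$ is the three-dimensional hyperbolic space. The inversion $(\tau,\zeta)=(\sigma,z)/(\sigma^2-z^2)$ gives
\begin{equation}\label{model}
g_0=\zeta^{-2}\left(d\zeta^2-d\tau^2+\tau^2\fg_0\right),\qquad \zeta\geq f(\tau):=\tfrac12\big(\sqrt{1+4\tau^2}-1\big).
\end{equation}
The brane is $\zeta=f(\tau)$. On it $\sigma=\tau/f(\tau)\sim1/\tau$, and time-like infinity corresponds to $\tau\to0^+$. The future Poincar\'e horizon is the regular hypersurface $\zeta=\tau$. We put
$$
T:=-\log\tau,\qquad y:=\frac{\zeta-f(\tau)}{\tau},\qquad\theta:=\frac\zeta\tau=y+\frac{f(\tau)}{\tau},
$$
and we work in the slab $0\leq y\leq2$. It contains the brane $y=0$ and the horizon, which is close to $y=1$. Its face $y=2$ is space-like.

We prescribe data close to those of $g_0$ on a slice that starts on a hyperboloid of the brane and ends beyond the horizon. Our main result, Theorem \ref{main}, says that the solution exists on the whole slab and converges to (\ref{model}). If $\varepsilon$ is the size of the data and $\kappa>0$, the induced metric $h=-d\sigma^2+\sigma^2\fg(\sigma)$ satisfies
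$$
\Vert\sigma^2Riem(h)\Vert_{L^2(\HH)}\lesssim\varepsilon\sigma^{-1},\qquad
\Vert\sigma^2Ric(h)\Vert_{H^k(\HH)}\lesssim\varepsilon\sigma^{-3+\kappa}.
$$
The first rate is that of a free gravitational wave in dimension four. The second measures the influence of the bulk. Like Friedrich's theorem for Minkowski space \cite{F}, the result concerns the future of a hyperboloidal slice. We do not treat a neighbourhood of spatial infinity.

The difficulty is that the brane approaches the conformal boundary $\theta=0$, where the equations are singular. In the next section we choose a gauge in which the singular terms are known exactly. In the third section the Bianchi identities are written as one Dirac equation, with a Hermitian mass and a reflecting boundary condition. In the fourth section we show that the derivatives of order $N$ of the curvature grow at most like $e^{\lambda T}$, with $\lambda$ \emph{independent of $N$}. The key is a Morawetz estimate, which expresses that the massive modes leak off the brane. In the fifth section we prove decay with a loss of derivatives, from a four-dimensional energy on the brane and a flat wave equation in $\RR^{1+5}$. The two estimates are combined in the last section.

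Let us place this work in the literature. The localization of linearized gravity is studied in \cite{RS}, \cite{GT}, \cite{B1}. Some exact solutions are singular on the horizon \cite{CG}. A linear instability of the horizon was reported in \cite{SSM}, whereas Tanaka \cite{T} found that linear perturbations are regular there. The use of the electric part of the bulk Weyl tensor as the main unknown comes from \cite{SSM}. The local theory for umbilic boundaries is due to Fournodavlos and Smulevici \cite{FS}. Su \cite{Su} has a global result for Ricci-flat metrics with totally geodesic boundary, and \cite{AAG} studies linear modes near an umbilic boundary under other boundary conditions. Our energy on the brane is the one used for the Milne model by Andersson and Moncrief \cite{AM}; see \cite{WY} for non-compact slices. The five-dimensional Weyl spinor and its Bianchi identity are found in \cite{DS}, \cite{GM}, and the red-shift commutation in \cite{DR}. We know of no earlier nonlinear stability theorem for the Randall--Sundrum model.

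\section{The Mixed Problem and the Geodesic Gauge}

We realize $\HH$ as the half-space $x^3>0$, with the orthonormal frame $D_i=x^3\partial_i$. The commutators of the $D_i$ have constant coefficients. These fields define the Sobolev spaces on $\HH$, and $H^2(\HH)\subset L^\infty(\HH)$.

We fix a compact space-like arc $\mathfrak s$ in $\{\tau>0,\ \zeta\geq f(\tau)\}$ that leaves the brane orthogonally and ends at a point where $\zeta>\tau$. We put $\Sigma:=\mathfrak s\times\HH$. Smooth data $(\bar g,\bar k)$ on $\Sigma$ are called \emph{admissible} if:
\begin{itemize}
\item they satisfy the constraint equations of (\ref{ein});
\item they satisfy to all orders the corner conditions for (\ref{bc}), with $\Sigma$ orthogonal to $\mathcal B$ (see \cite[Section 3]{FS});
\item their difference with the data of $g_0$ belongs to $H^\infty(\Sigma)=\bigcap_sH^s(\Sigma)$.
\end{itemize}
We denote by $\varepsilon_s$ the $H^s$ norm of this difference. No condition is imposed at the other end of $\mathfrak s$.

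For $T_0$ large, the region $\{T\geq T_0,\ 0\leq y\leq3\}$ lies in the future domain of dependence of $\Sigma$ for $g_0$. Let $\mathcal K$ be the part of the causal past of $\{T=T_0+3,\ 0\leq y\leq3\}$ that lies in the future of $\Sigma$. It is the product of $\HH$ and a compact set.

\begin{Proposition}\label{local}
Admissible data have a smooth development solving (\ref{ein}), (\ref{bc}), locally unique up to isometry. Its time of existence is bounded below in terms of a fixed $C^{s_0}$ norm of the data and of the inverse metric, and $g-g_0$ remains in $H^\infty$. Given $T_0$ and $s'$, there exist $s$ and $C$ such that, for $\varepsilon_s$ small, the development is defined on $\mathcal K$ and $\Vert g-g_0\Vert_{H^{s'}(\mathcal K)}\leq C\varepsilon_s$.
\end{Proposition}

{\it Proof.} The local existence and uniqueness are proved in \cite{FS} for $Ric(g)=0$ in dimension four. We recall the argument, which uses neither the dimension nor the cosmological constant. Let $(x^\mu,r)$ be Gaussian coordinates of the brane for $g_0$, and put $\Xi^\alpha:=g^{\beta\gamma}(\Gamma[g]-\Gamma[g_0])^\alpha_{\beta\gamma}$. One solves the quasilinear wave system
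$$Ric_{\alpha\beta}+4g_{\alpha\beta}=\nabla_{(\alpha}\Xi_{\beta)},$$
with the conditions $g_{r\mu}=0$, (\ref{bc}) and $\Xi_r=0$ at $r=0$. These are a Dirichlet condition for $g_{r\mu}$, and Robin conditions for $g_{\mu\nu}$ and $g_{rr}$ along the conormal direction. The standard energy estimates for this problem give existence, persistence of regularity and Lipschitz dependence on the data. They are uniform on $\HH$, which is homogeneous, and $g_0$ is a solution.

By the Codazzi equation, (\ref{bc}) implies $Ric_{r\mu}=0$ on the boundary. This is a homogeneous Robin condition for $\Xi_\mu$. Since $\Xi$ solves a homogeneous wave equation with zero data, it vanishes. Uniqueness follows by putting any solution in this gauge. \fin

We now construct the gauge. The indices have the ranges $1\leq i,j\leq3$, $0\leq a,b,c,d\leq3$ and $0\leq A,B\leq4$. We introduce the parameter $\beta$ by
$$
\tau=\tfrac12\sinh\beta,\qquad f=\sinh^2(\beta/2),\qquad\sigma=\coth(\beta/2).
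$$
Then $f'(\tau)=\tanh\beta$, and
\begin{equation}\label{ident}
\begin{gathered}
d\log f=-\sinh\beta\,d\sigma,\qquad d\tau=-f\cosh\beta\,d\sigma,\qquad d\beta=-2f\,d\sigma,\\
\sigma\sinh\beta=1+\cosh\beta,\qquad\sigma\cosh\beta-\sinh\beta=\sigma.
\end{gathered}
\end{equation}

On the brane we take Gaussian coordinates issued from the section $T=T_0$, so that $h=-d\sigma^2+\sigma^2\fg(\sigma)$. The functions $\beta$, $\tau$, $f$ on the brane are defined from $\sigma$ by the above formulas. We put $v_0=\partial_\sigma$, and we complete it to an $h$-orthonormal frame $(v_a)$ parallel along $v_0$, starting from the orthonormalization of the $D_i$. We define
$$
\mathsf u_0=\cosh\beta\,v_0+\sinh\beta\,\mathsf n,\qquad\mathsf u_i=v_i,\qquad\mathsf u_4=\cosh\beta\,\mathsf n+\sinh\beta\,v_0.
$$
From each point of the brane we issue the geodesic tangent to $\mathsf u_4$. Along it we keep $(\tau,x)$ constant, we transport the $\mathsf u_A$ by parallelism, and we put $\zeta:=fe^{\text{arc length}}$. On $T\mathcal B$ we have $g(\mathsf u_4,\cdot)=d\log f$ by (\ref{ident}). The Gauss lemma therefore gives the Fefferman--Graham form
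\begin{equation}\label{FG}
g=\zeta^{-2}\hat g,\qquad\hat g=d\zeta^2+g_\zeta,\qquad\mathcal B=\{\zeta=f(\tau)\}.
\end{equation}
For $g=g_0$ we recover (\ref{model}). From now on $T$, $y$, $\theta$ refer to these coordinates, and $\partial_T$ is taken at fixed $y$.

The letter $Z$ denotes any of the vector fields
$$
\partial_T,\qquad\theta\partial_y=\zeta\partial_\zeta,\qquad D_1,\ D_2,\ D_3,
$$
and $Z^I$ denotes a word of length $|I|$ in these fields. A \emph{symbol}, written $\cS$, is a scalar or matrix function of $(T,y)$ with all $Z^I\cS$ bounded for $T\geq1$, $0\leq y\leq2$. We have $\tau\lesssim\theta\lesssim1$, and $\theta$, $\tau/\theta$, $y/\theta$, $\beta/\tau$, $\tau^{-1}\partial_T\theta$ are symbols. The commutators of the $Z$ have the form $\cS Z$, and so does
$$-\tau\partial_\tau=\partial_T+(y+\tanh\beta)\partial_y.$$
The sign $*$ denotes a bilinear expression whose coefficients are symbols.

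The frame $e_A:=\zeta^{-1}\mathsf u_A$ is $\hat g$-orthonormal and parallel along $e_4=\partial_\zeta$. Let $\vartheta^A$ be the dual frame, $\omega^A{}_B$ the connection forms, and $w_{ABCD}$ the components of the Weyl tensor of $\hat g$. We put
$$
B_{abc}:=w_{abc4},\qquad E_{ab}:=w_{a4b4},\qquad(\bW,\bB,\bE):=\tau^2(w,B,E),
$$
$$
\Theta^a:=\tau^{-1}\vartheta^a,\qquad\Pi^a:=\theta^{-1}\omega^a{}_4.
$$
The Weyl tensor of $g$ has the components $\theta^2\bW$ in the frame $(\mathsf u_A)$. The forms $\Theta^a$, $\omega^{ab}$, $\Pi^a$ have no $d\zeta$ component. We expand them on $dT$ and the dual frame of $(D_i)$, and we denote by $\ba$ the collection of their components minus their values for $g_0$, which are constants. The letter $\cF$ denotes any smooth function of $\ba$ vanishing at $\ba=0$.

By the Gauss and Codazzi equations, (\ref{bc}) gives on the brane
\begin{equation}\label{gauss}
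\begin{gathered}
\bW(v_a,v_b,v_c,\mathsf n)=0,\qquad\sigma^2Riem(h)_{abcd}=\bW(v_a,v_b,v_c,v_d),\\
\sigma^2Ric(h)_{ab}=-\bW(v_a,\mathsf n,v_b,\mathsf n).
\end{gathered}
\end{equation}
Here $\bW$ is regarded as the tensor with components $\bW_{ABCD}$ in the frame $(\mathsf u_A)$.

\begin{Lemma}\label{struct}
In the bulk we have
\begin{equation}\label{odey}
\partial_y\Theta^a=\theta\,\Pi^a,\qquad\partial_y\Pi^a=-\theta^{-1}\bE^a{}_c\Theta^c,\qquad\partial_y\omega^{ab}=-\bB^{ab}{}_c\Theta^c.
\end{equation}
On the brane, $(\Theta^i)$ is an orthonormal coframe of $\fg(\sigma)$ with connection forms $\omega^{ij}$. With $\xi^i:=\sigma\partial_\sigma\Theta^i$, we have there
\begin{equation}\label{bv}
\Theta^0=dT,\qquad\omega^i{}_0=-\Theta^i+\cosh\beta\,\xi^i,\qquad\Pi^0=0,\qquad\Pi^i=(1+\cosh\beta)\xi^i,
\end{equation}
\begin{equation}\label{odeT}
\partial_\sigma(\sigma\xi^i)=\bW*\Theta,\qquad\sigma\partial_\sigma\omega^{ij}=\bW*\Theta,
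\end{equation}
\begin{equation}\label{gauss3}
Ric(\fg)+2\fg=\bW*1+\xi*1+\xi*\xi\quad\text{in the coframe }(\Theta^i).
\end{equation}
\end{Lemma}

{\it Proof.} Since $g$ is Einstein and $|d\zeta|_{\hat g}=1$, the Schouten tensor of $\hat g$ is $-\zeta^{-1}\hat\nabla^2\zeta$. The curvature forms are therefore $w^{AB}+P^A\wedge\vartheta^B+\vartheta^A\wedge P^B$, with $P^a=-\zeta^{-1}\omega^a{}_4$ and $P^4=0$. We contract the structure equations with $\partial_\zeta$ and find
$$
\partial_\zeta\vartheta^a=\omega^a{}_4,\qquad\partial_\zeta\omega^a{}_4=\zeta^{-1}\omega^a{}_4-E^a{}_c\vartheta^c,\qquad\partial_\zeta\omega^{ab}=-B^{ab}{}_c\vartheta^c.
$$
This is (\ref{odey}).

The connection forms of $g$ in the frame $(\mathsf u_A)$ are $\omega^a{}_b$ and $\omega^a{}_4-\zeta^{-1}\vartheta^a$. For $U$ tangent to the brane we have $\nabla_U\mathsf n=-U$ and
$$\nabla_Uv_0=\sum_i(\Theta^i+\xi^i)(U)\,v_i-d\sigma(U)\,\mathsf n.$$
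Differentiating $\mathsf u_0$ and $\mathsf u_4$ and using (\ref{ident}), we get (\ref{bv}). Equations (\ref{odeT}) are the structure equations of $h$ contracted with $\partial_\sigma$, and (\ref{gauss3}) is the Gauss equation of the slices of the brane. In both we have used (\ref{gauss}). \fin

\section{The Bianchi Identities as a Dirac Equation}

We need two forms of the Bianchi identities. The first is tensorial. Let $\nabla_a$ be the Levi-Civita connection of $g_\zeta$.

\begin{Lemma}\label{tensor}
Modulo terms of the form $\tau^{-1}\theta(1+\cF)\,\Pi*w$, we have
\begin{align}
\zeta\,\partial_\zeta(\zeta^{-1}B_{abc})&=\nabla_bE_{ac}-\nabla_aE_{bc},\label{b1}\\
\zeta^2\partial_\zeta(\zeta^{-2}E_{bc})&=\nabla^aB_{abc},\label{b2}\\
\nabla^aE_{ab}&=0,\label{b3}\\
\partial_\zeta w_{abcd}&=\nabla*B+\zeta^{-1}*E.\label{b4}
\end{align}
\end{Lemma}

{\it Proof.} The Weyl tensor of $g$ is closed and divergence free. In terms of $\hat g$, this reads
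$$
d^\omega w^{AB}=\zeta^{-1}\left(\vartheta^B\wedge w^{A4}-\vartheta^A\wedge w^{B4}\right),\qquad\hat\nabla^A(\zeta^{-2}w_{ABCD})=0.
$$
The first identity, evaluated on $(e_4,e_a,e_b)$, gives (\ref{b1}) and (\ref{b4}). The second gives (\ref{b2}) and (\ref{b3}). The difference between $\hat\nabla_a$ and $\nabla_a$ is made of the coefficients $\omega^b{}_4(e_a)=\theta\Pi^b(e_a)$. \fin

For the energy estimates we use spinors. Let $\mathbb S=\mathbb C^4$, with $\gamma^A\gamma^B+\gamma^B\gamma^A=2\eta^{AB}$, where $\gamma^0$ is skew-Hermitian and the other matrices are Hermitian. The invariant symplectic form identifies $End(\mathbb S)$ with $\mathbb S\otimes\mathbb S$. The equivariant map
$$W\mapsto W_{ABCD}\,\gamma^A\gamma^B\otimes\gamma^C\gamma^D$$
identifies the complex Weyl tensors with the totally symmetric elements of $\mathbb S^{\otimes4}$ (see \cite{DS}, \cite{GM}).

On $\mathbb S^{\otimes4}$, $\gamma^A$ acts on the first factor, and $\Gamma_j$ denotes $\gamma^4$ acting on the $j$-th factor. We introduce the commuting Hermitian matrices
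$$
m:=\tfrac12(\Gamma_2+\Gamma_3+\Gamma_4),\qquad q:=m\Gamma_2\Gamma_3\Gamma_4,\qquad\cR:=\Gamma_1\Gamma_2\Gamma_3\Gamma_4.
$$
The matrices $m$ and $q$ commute with all the $\gamma^A$, while $\cR$ anticommutes with the $\gamma^a$. The eigenvalues of $q$ are $\frac32$ and $-\frac12$. Hence
\begin{equation}\label{alg}
q^2-q=\tfrac34,\qquad m^2=q^2,\qquad\gamma^4\partial_y+\frac m\theta=\gamma^4D_y,\quad\text{where }D_y:=\partial_y+\frac{q\cR}\theta.
\end{equation}
On Weyl tensors, $\cR$ is the reflection in the fourth direction. We put $\psi^-:=\frac12(1-\cR)\psi$.

We adapt the frame to the brane by a boost:
$$
\tilde e_0=\tau(\cosh\beta\,e_0-\sinh\beta\,e_4),\quad\tilde e_i=\tau e_i,\quad\tilde e_4=\tau(\cosh\beta\,e_4-\sinh\beta\,e_0).
$$
This frame is orthonormal for $\tilde g:=\theta^2g$. At $y=0$ the $\tilde e_a$ are tangent to the brane. Let $\psi$ be the spinor associated with the components of $\theta^{-3/2}\bW$ in the boosted frame, and let $\cD:=\gamma^A\tilde e_A$, acting on components.

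\begin{Proposition}\label{dirac}
We have
\begin{equation}\label{D}
\cD\psi+\frac m\theta\psi=M\psi,\qquad\psi^-=0\ \text{ at }y=0,
\end{equation}
where $M=\cS+\cS\cF$ and
\begin{equation}\label{D0}
\cD=\cD_0+(\tau+\cF)\cS Z,\qquad\cD_0:=\gamma^0(\partial_T+y\partial_y)+\gamma^iD_i+\gamma^4\partial_y.
\end{equation}
Finite sums of such terms are understood.
\end{Proposition}

{\it Proof.} Let $\Psi$ be the Weyl spinor of $g$ in the frame $(\mathsf u_A)$. The product of three Dirac matrices is the sum of their antisymmetrized product and of traces. So the Bianchi identity and its trace give $\gamma^A\nabla^g_{e_A}\Psi=0$. On each factor we have $\nabla^g_{e_a}=\hat\nabla_{e_a}-\frac1{2\zeta}\gamma_a\gamma_4$ and $\nabla^g_{e_4}=\hat\nabla_{e_4}$.

The invariant operator $\gamma^A\otimes\gamma_A$ is scalar on the irreducible space $Sym^2\mathbb S$. Evaluating it on a highest weight vector shows that it is the identity. Therefore, for $j\geq2$,
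$$
\gamma^a(\gamma_a\gamma_4)_{(j)}\Psi=-\Gamma_j(1-\Gamma_1\Gamma_j)\Psi=(\Gamma_1-\Gamma_j)\Psi,
$$
while the first factor contributes $4\Gamma_1\Psi$. We obtain
$$\gamma^A\hat\nabla_A\Psi-\frac7{2\zeta}\Gamma_1\Psi+\frac m\zeta\Psi=0,\quad\text{that is}\quad\Big(\gamma^A\hat\nabla_A+\frac m\zeta\Big)\zeta^{-7/2}\Psi=0.$$
Up to the boost, $\psi=\tau^{7/2}\zeta^{-7/2}\Psi$. We multiply the equation by $\tau$. The connection coefficients and the power of $\tau$ produce terms of the form $M\psi$. The boost changes $m$ by $\tau\cS$, and $\tau/\theta$ is a symbol. This proves the equation. The boundary condition is the first identity in (\ref{gauss}).

Finally, for $\ba=0$ we have $\tilde e_i=D_i$ and
$$\tilde e_0=\cosh\beta\,(\partial_T+y\partial_y),\qquad\tilde e_4=\frac{\partial_y}{\cosh\beta}-\sinh\beta\,(\partial_T+y\partial_y).$$
The $e_a$ are tangent to the level sets of $\zeta$, so their perturbations only involve $\tau\partial_\tau$ and the $D_i$. This gives (\ref{D0}). \fin

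In the sequel $\Vert\cdot\Vert$ is the norm of $L^2([0,2]_y\times\HH)$ at a fixed time.

\begin{Lemma}\label{basic}
Let $\varphi$ be $\mathbb S^{\otimes4}$-valued, of class $H^\infty$, with $\varphi^-=0$ at $y=0$.

(i) There is an absolute constant $\Lambda>0$ with the following property. Suppose that $\tau$, $\ba$ and $Z\ba$ are uniformly small for $T\geq T_0$. If $l\geq0$ and $(\cD+m/\theta-M+l\gamma^0)\varphi=G$, then
$$
\Vert\varphi(T)\Vert\lesssim e^{\Lambda(T-T_0)}\Vert\varphi(T_0)\Vert+\int_{T_0}^Te^{\Lambda(T-T')}\Vert G(T')\Vert\,dT'.
$$

(ii) If $\varphi$ is supported in $y\leq1/2$, then
$$
\sum_i\Vert D_i\varphi\Vert+\Vert\partial_y\varphi^-\Vert+\Vert\theta^{-1}\varphi^-\Vert\lesssim\Vert(\cD_0+m/\theta)\varphi\Vert+\Vert\partial_T\varphi\Vert+\Vert\varphi\Vert.
$$
\end{Lemma}

{\it Proof.} (i) The operator $-\gamma^0\cD$ is symmetric hyperbolic, and the divergence of its coefficients is bounded. The singular term $\gamma^0m/\theta$ is skew-Hermitian, so it drops out of the energy identity. The term containing $l$ is a damping. At $y=0$ the flux is a multiple of $\langle\gamma^0\gamma^4\varphi,\varphi\rangle$, which vanishes because $\gamma^0\gamma^4$ anticommutes with $\cR$. At $y=2$ the coefficient of $\partial_y$ is close to $2-\gamma^0\gamma^4>0$, so the flux is outgoing. The Gronwall lemma concludes.

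(ii) The operator $D_\HH:=\gamma^i(D_i+\frac12\mathrm{div}\,D_i)$ is elliptic and skew-adjoint on $\HH$. It commutes with $m$ and anticommutes with $\gamma^4$ and $\cR$. Therefore $D_\HH\varphi$ is orthogonal to $m\theta^{-1}\varphi$ for the real scalar product. It is also orthogonal to $\gamma^4\partial_y\varphi$, since the boundary term $\langle\gamma^4D_\HH\varphi,\varphi\rangle$ vanishes. Thus
$$
\Vert D_\HH\varphi+\gamma^4D_y\varphi\Vert^2=\Vert D_\HH\varphi\Vert^2+\Vert D_y\varphi\Vert^2.
$$
The remaining term of $\cD_0$ is absorbed, because $\Vert y\partial_y\varphi\Vert\leq\frac12\Vert D_y\varphi\Vert+C\Vert\varphi\Vert$. Finally $D_y$ commutes with $\cR$, and an integration by parts with (\ref{alg}) gives
$$\Vert D_y\varphi^-\Vert^2=\Vert\partial_y\varphi^-\Vert^2+\tfrac34\Vert\theta^{-1}\varphi^-\Vert^2.$$
\fin

\section{Energy Estimates near the Brane}

We use the norms
$$
\Vert u\Vert_j:=\sum_{|I|\leq j}\Vert Z^Iu\Vert,\qquad|u|_j:=\sum_{|I|\leq j}\ \sup_{0\leq y\leq2}\Vert Z^Iu(T,y,\cdot)\Vert_{L^2(\HH)}.
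$$
The one-dimensional Sobolev inequality in the variable $\log\theta$ gives
\begin{equation}\label{trace}
|\theta^{-1}u|_j\lesssim\Vert\theta^{-3/2}u\Vert_{j+1}.
\end{equation}
We shall also interpolate. Let $n_j$ be one of these two families of norms, or the analogous family on the brane. Suppose that $n_0(u)\leq Ae^{r_0T}$ and $n_J(u)\leq Ae^{r_JT}$ on an interval of length at least one, with $r_0\leq r_J$. Then $n_j(u)\lesssim Ae^{r_jT}$, where $r_j$ is affine in $j$. Indeed, the Landau--Kolmogorov inequality along the flow of each $Z$ gives $n_j^2\lesssim n_{j-1}n_{j+1}$ for the suprema over unit time intervals.

We fix the exponents
$$
\delta:=\frac9{10},\qquad\lambda:=\max(\Lambda+1,4),\qquad\mu:=\frac{\lambda+\delta}{N-1},\qquad\nu:=\frac{\lambda+\delta-1}N,
$$
where $N$ is a large integer. Note that $N(\mu-\nu)=1+\mu$. The parameters are chosen in this order: $N$ large, $T_0$ large, the data small. Implicit constants may depend on $N$, but not on $T_0$, on the data, or on the time of existence. We write $o(1)$ for a constant that tends to $0$ as $T_0\to\infty$.

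By Proposition \ref{local} and the smooth dependence of geodesics on the metric, there is $s$ such that, for $\varepsilon_s$ small, the gauge exists for $T_0\leq T\leq T_0+2$, $0\leq y\leq2$. There it satisfies
\begin{equation}\label{init}
\Vert\psi\Vert_{N+1}+|\ba|_{N+1}\leq\varepsilon_1e^{-10T_0},\qquad\varepsilon_1:=C(T_0)\,\varepsilon_s\leq1.
\end{equation}
We put $\dot\ba:=(\partial_T\ba,\theta\partial_y\ba)$. In this section and the next, we assume that the solution exists in this gauge for $T_0\leq T\leq T_*$, with $T_*\geq T_0+2$, that $\ba$ is of class $H^\infty$, and that
\begin{equation}\label{boot}
\begin{aligned}
\Vert\psi\Vert_N&\leq\varepsilon_1e^{\lambda T},&|\bW|_0&\leq\varepsilon_1e^{-\delta T},\\
|\theta^{-1}\dot\ba|_{N-1}&\leq\varepsilon_1e^{(\lambda+\mu)T},\qquad&|\dot\ba|_0&\leq\varepsilon_1e^{(2\mu-\delta)T}.
\end{aligned}
\end{equation}
We call a function \emph{small} if its norm $\Vert\cdot\Vert$ is at most $o(1)\varepsilon_1e^{\lambda T}$. We call a word $Z^I$ \emph{allowed} if $|I|\leq N-1$, or if $|I|=N$ and the word contains $\partial_T$ or $\theta\partial_y$.

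\begin{Lemma}\label{prod}
We have
\begin{equation}\label{h1}
\Vert\psi\Vert_j\lesssim\varepsilon_1e^{(\lambda-\nu(N-j))T},\quad j\leq N,
\end{equation}
\begin{equation}\label{h2}
|\bW|_j+e^{-2\mu T}|\dot\ba|_j\lesssim\varepsilon_1e^{(\mu j-\delta)T},\quad j\leq N-1,
\end{equation}
\begin{equation}\label{h3}
\Vert Z^I\ba\Vert_{L^\infty}\leq o(1)\big(1+e^{(\nu|I|-\frac14)T}\big),\quad|I|\leq N/2+2.
\end{equation}
In particular $Z^J\psi$ is small for $|J|\leq N-1$. Moreover, $Z^I\cF\cdot Z^J\psi$ is small if $Z^I$ is allowed, $|J|\leq N$ and $|I|+|J|\leq N+1$.
\end{Lemma}

{\it Proof.} We have $\Vert\psi\Vert_0\lesssim\tau^{-1}|\bW|_0$, and $|\bW|_{N-1}\lesssim\Vert\psi\Vert_N$ by (\ref{trace}). Interpolation gives (\ref{h1}) and (\ref{h2}). For $j\leq N/2+2$ and $N$ large, we have $\mu(j+4)-\delta\leq\nu j-\frac13$. Hence, by the Sobolev embedding,
\begin{equation}\label{h4}
\Vert Z^I\bW\Vert_{L^\infty}+\Vert Z^I\dot\ba\Vert_{L^\infty}\lesssim\varepsilon_1e^{(\nu|I|-\frac13)T},\quad|I|\leq N/2+2.
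\end{equation}
An integration in $T$, with (\ref{init}), gives (\ref{h3}).

Interpolation also gives $|\theta^{-1}\dot\ba|_j\lesssim\varepsilon_1e^{(\lambda-\nu(N-j)+2\mu)T}$ for $j\leq N-1$. For $j\geq N/2$ the exponent is at least $2$, and $\theta(T')\lesssim e^{T-T'}\theta(T)$ for $T'\leq T$. So we can integrate in $T$ without loss. For every allowed word of length at least $N/2$, we get
\begin{equation}\label{h5}
|\theta^{-1}Z^I\ba|_0\lesssim\varepsilon_1e^{(\lambda-\nu(N-|I|)+2\mu)T}.
\end{equation}

By the chain rule, it remains to estimate $Z^{I_1}\ba\cdots Z^{I_r}\ba\,Z^J\psi$, with $r\geq1$, allowed words $Z^{I_i}$, and total length at most $N+1$. If all $|I_i|\leq N/2+2$, then (\ref{h1}) and (\ref{h3}) show that this product is small. Otherwise one word, say $Z^{I_1}$, is long and all the others are short. We use (\ref{h5}) for it, (\ref{h3}) for the other factors $\ba$, and
$$\Vert\theta Z^J\psi\Vert_{L^2_yL^\infty(\HH)}\lesssim T^{1/2}\varepsilon_1e^{(\nu|J|-\frac13)T},$$
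which follows from (\ref{h4}). The product is $O(\varepsilon_1T^{1/2}e^{(\lambda+\nu+2\mu-\frac13)T})$, and so it is small. \fin

We first improve the bounds on the metric.

\begin{Proposition}\label{metric}
We have $|\theta^{-1}\dot\ba|_{N-1}\lesssim\varepsilon_1e^{\lambda T}$ and $|\dot\ba|_0\lesssim\varepsilon_1Te^{(\mu-\delta)T}$.
\end{Proposition}

{\it Proof.} Let $G$ be any of the sources $\bW*\Theta$ in (\ref{odey}) and (\ref{odeT}). By Lemma \ref{prod}, $\Vert\theta^{-3/2}Z^IG\Vert\lesssim\varepsilon_1e^{\lambda T}$ for every allowed word. Then (\ref{trace}) gives $|\theta^{-1}G|_{N-1}\lesssim\varepsilon_1e^{\lambda T}$.

On the brane $\theta^{-1}=\sigma\simeq e^T$. We integrate (\ref{odeT}) and use (\ref{bv}). This shows that $\sigma\xi$, $\sigma\Pi$ and $\sigma\partial_T\ba$, with their tangential derivatives up to order $N-1$, are $O(\varepsilon_1e^{\lambda T})$ in $L^2(\HH)$.

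Now let $Z^I$ be a word in $\partial_T$ and the $D_i$, with $|I|\leq N-1$. We apply $Z^I$ and $Z^I\partial_T$ to (\ref{odey}) and integrate from $y=0$. Only allowed words $Z^{I'}$ fall on $G$, and
$$
\int_0^y\theta^{-1}\Vert Z^{I'}G\Vert_{L^2(\HH)}\,dy'\lesssim\theta\,\Vert\theta^{-3/2}Z^{I'}G\Vert.
$$
We obtain the required bound for $Z^I\Pi$, $Z^I\partial_T\Pi$ and $Z^I\partial_T\omega^{ab}$, and then for $Z^I\partial_T\Theta$. The derivatives that contain $\theta\partial_y$ are read from (\ref{odey}).

The second bound is obtained by the same integrations, from $|G|_1\lesssim\varepsilon_1e^{(\mu-\delta)T}$, $\delta<1$ and $\int_0^2\theta^{-1}dy\lesssim T$. \fin

The main result of this section is the estimate of top order.

\begin{Proposition}\label{top}
We have $\Vert\psi\Vert_N\leq o(1)\,\varepsilon_1e^{\lambda T}$.
\end{Proposition}

{\it Proof. Step 1: commutation.} We twist the time derivative, and put
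$$
X:=\partial_T+q\,\partial_T\log\theta.
$$
This operator commutes with the $\gamma^A$, the $D_i$ and $\cR$, and it preserves the boundary condition. Its essential property is
\begin{equation}\label{comm}
[X,D_y]\varphi=q(\cR-1)\,\partial_T(\theta^{-1})\,\varphi=\frac\tau{\theta^2}\,\cS\,\varphi^-.
\end{equation}
So the singular commutator only involves the part that vanishes on the brane.

Let $Y^I$ be a word in $X$ and the $D_i$, with $|I|\leq N-1$, or let $Y^I=X^N$. From (\ref{D}), (\ref{D0}) and (\ref{comm}) we get
\begin{equation}\label{commuted}
\Big(\cD+\frac m\theta-M\Big)Y^I\psi=\frac\tau{\theta^2}\sum_{|J|<|I|}\cS\,Y^J\psi^-+R_I.
\end{equation}
The remainder $R_I$ is a sum of terms of two types:
\begin{itemize}
\item $\cS Z^J\psi$ with $|J|\leq|I|$; if $Y^I$ is a power of $X$, the terms with $|J|=|I|$ carry a factor $\tau$;
\item $\cS\,Z^K\cF\,Z^J\psi$ with $|J|\leq|I|$ and $|K|+|J|\leq|I|+1$, where $Z^K$ is a subword of $Y^I$ with $X$ replaced by $\partial_T$.
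\end{itemize}
By Lemma \ref{prod}, $R_I$ is small.

{\it Step 2: elliptic estimates.} Let $\chi_0(y)\geq0$ be equal to $1$ for $y\leq1/4$ and to $0$ for $y\geq1/2$. We apply Lemma \ref{basic}(ii) to $\chi_0Y^I\psi$, for $|I|\leq N-1$. The term $(\cD-\cD_0)Y^I\psi$ is small. By induction on $|I|$, we get
\begin{equation}\label{hardy}
\Vert\theta^{-1}Y^I\psi^-\Vert+\Vert\partial_yY^I\psi^-\Vert\lesssim\Vert\psi\Vert_{|I|+1}+o(1)\varepsilon_1e^{\lambda T}.
\end{equation}
Indeed, (\ref{hardy}) at the lower orders shows that the singular terms of (\ref{commuted}) with $|J|\leq N-2$ are small.

The same lemma bounds $\chi_0D_iY^I\psi$ by $\chi_0XY^I\psi$ and small terms. So we can trade the $D_i$ for $X$, one at a time. The matrix $\gamma^4+y\gamma^0$ is invertible for $y\leq1/2$, and hence (\ref{D}) also allows us to trade each $\theta\partial_y$ for $\partial_T$ and the $D_i$, modulo small terms. We conclude that
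\begin{equation}\label{near}
\sum_{|I|\leq N}\Vert Z^I\psi\Vert_{L^2(y\leq1/4)}\lesssim\Vert X^N\psi\Vert+o(1)\varepsilon_1e^{\lambda T}.
\end{equation}
Equation (\ref{D}) also gives $\partial_y\psi=-\theta^{-1}q\cR\psi+\cS(1+\cF)(Z\psi,\psi)$. Therefore
\begin{equation}\label{normal}
\Vert\partial_yZ^J\psi\Vert\lesssim\tau^{-1}\Vert\psi\Vert_{N-1}+\varepsilon_1e^{\lambda T}\leq o(1)\tau^{-1}\varepsilon_1e^{\lambda T},\qquad|J|\leq N-1.
\end{equation}

{\it Step 3: the Morawetz estimate.} When $Y^I=X^N$, the only term on the right of (\ref{commuted}) that is not yet known to be small is $\tau\theta^{-2}\cS v$, where $v:=X^{N-1}\psi^-$. We claim that, on every unit interval $[T-1,T]\subset[T_0,T_*]$,
\begin{equation}\label{mor}
\int_{T-1}^T\Vert\tau\theta^{-2}v\Vert^2\,dT'\leq o(1)\varepsilon_1^2e^{2\lambda T}.
\end{equation}

Put $\varphi:=X^{N-1}\psi$ and $G:=(\cD+m/\theta)\varphi$. By (\ref{commuted}), $G$ is a sum of three kinds of terms:
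\begin{gather*}
\cS Z^J\psi\ \ (|J|\leq N-1),\qquad\tau\theta^{-2}\cS X^j\psi^-\ \ (j\leq N-2),\\
\cS\,\partial_T^j\cF\,Z^J\psi\ \ (j,|J|\leq N-1,\ j+|J|\leq N).
\end{gather*}
We apply to them $\cD-m/\theta=\gamma^4\partial_y-m/\theta+\cS(1+\cF)Z$. We use (\ref{normal}) for the first kind, (\ref{hardy}) for the second, and Lemma \ref{prod} for the third. It follows that $\tau(\cD-m/\theta)G$ is small.

On the other hand, (\ref{alg}) gives
$$
\Big(\cD-\frac m\theta\Big)\Big(\cD+\frac m\theta\Big)\varphi=\square_{\tilde g}\varphi-\frac{q^2+q\cR}{\theta^2}\varphi+O\big(|\partial_y\varphi|+|Z\varphi|+\theta^{-1}|\varphi|\big),
$$
where $\square_{\tilde g}$ is the scalar wave operator. After multiplication by $\tau$, the last term is small, by (\ref{normal}). We project on $\cR=-1$ and obtain
$$
\square_{\tilde g}v-\frac3{4\theta^2}v=F,\qquad v|_{y=0}=0,\qquad\Vert F\Vert\leq o(1)\tau^{-1}\varepsilon_1e^{\lambda T}.
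$$
The first derivatives of $\tilde g$ are bounded, including $\partial_y\tilde g$ since $\partial_y\Theta=\theta\Pi$. We multiply by $\chi_0\partial_y\bar v$ and integrate over $[T-1,T]\times[0,2]\times\HH$. The brane contributes $-\frac12\tilde g^{yy}|\partial_yv|^2$ and the potential contributes $-\frac34\chi_0\theta^{-3}|v|^2$. These two terms have the same sign. Hence
$$
\int_{T-1}^T\Vert\theta^{-3/2}v\Vert^2dT'\lesssim\sup_{[T-1,T]}\left(\mathcal E^2+\Vert F\Vert\,\mathcal E\right),\qquad\mathcal E:=\Vert\partial_yv\Vert+\Vert v\Vert_1.
$$
By (\ref{hardy}), $\mathcal E\lesssim\varepsilon_1e^{\lambda T}$. Since $\tau^2\theta^{-4}\lesssim\tau\theta^{-3}$, we get (\ref{mor}).

{\it Step 4: conclusion.} We apply Lemma \ref{basic}(i) to $X^N\psi$. By (\ref{init}), (\ref{mor}) and $\lambda>\Lambda$, the function $X^N\psi$ is small. By (\ref{near}), so are all the derivatives of order at most $N$ in $y\leq1/4$.

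Away from the brane we use the red-shift. Let $\chi_1(y)$ vanish for $y\leq1/8$ and be equal to $1$ for $y\geq1/4$. We put $\varphi_l:=\chi_1\partial_y^l\partial_T^{N-l}\psi$, for $0\leq l\leq N$. Since $[\partial_y^l,y\partial_y]=l\partial_y^l$, we have
$$
(\cD+m/\theta-M+l\gamma^0)\varphi_l=G_l.
$$
Here $G_l$ consists of terms that are small by Lemma \ref{prod}, and of a term of order $N$ supported in $1/8\leq y\leq1/4$, which we have just shown to be small. So $\varphi_l$ is small by Lemma \ref{basic}(i). Finally, for $y\geq1/4$, equation (\ref{D}) and the ellipticity of $\gamma^iD_i$ on $\HH$ allow us to trade each $D_i$ for $\partial_T$ and $\partial_y$. \fin

\section{Asymptotics of the Curvature}

We begin with two independent lemmas. The first concerns Minkowski space $\RR^{1+5}$, in which we write the metric as $-d\tau^2+\tau^2\fg_0+|d\bz|^2$, with $\bz\in\RR^2$. Let
$$\mathcal C:=\{T_0\leq T\leq T_1,\ |\bz|\leq f(\tau)+2\tau\}.$$
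We consider two-tensors $u_{ab}$ on the factor $\RR^{1+3}$, depending on $\bz$. They are measured in an orthonormal frame containing $\partial_\tau$.

\begin{Lemma}\label{flat}
Let $0\leq r\leq1$. Suppose that $u$ vanishes near $T=T_0$, and that $F:=\square u$ satisfies in $\mathcal C$
$$
\sum_{i+j\leq3}\tau^6\Vert(\tau\partial_\tau)^iF(\tau,\cdot,\bz)\Vert_{H^j(\HH)}\leq A\tau^r\big(|\bz|/\tau+\tau\big)^{-2}.
$$
Then $\tau^4\Vert u(\tau,\cdot,\bz)\Vert_{L^2(\HH)}\lesssim AT^4\tau^r$ in $\mathcal C$.
\end{Lemma}

{\it Proof.} For each $\bz$, we extend $F$ beyond the future boundary of $\mathcal C$ over one unit of $T$, by a higher order reflection and a cut-off. The bound on $F$ is preserved up to a constant. The set $\mathcal C$ contains its own causal past in $T\geq T_0$, so $u$ coincides in $\mathcal C$ with the retarded solution. By a partition of unity, we write $F$ as a sum of pieces $F_{n,p}$. Each piece is supported in $|T-n|\leq1$ and in a unit ball centred at a point $x_p$ of a lattice of $\HH$. Here $n$ is an integer, and by a lattice we mean a maximal $\frac12$-separated set.

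Consider one piece. After a dilation by $e^n$ and a Lorentz transformation, we may assume that $x_p$ is at rest and that the piece is supported in a fixed bounded subset of the past cone $t<-|\mathbf x|$. Here $(t,\mathbf x)$ are Cartesian coordinates with $t=-\tau\cosh d(x,x_p)$. We take the Fourier transform in $(t,\mathbf x)$, with the weight $e^{-t}$. The Cartesian components of the retarded solution are then given by the convolution in $\bz$ with $-\frac1{2\pi}K_0(\varkappa|\bz|)$, where $K_0$ is the Macdonald function and $\varkappa^2=(1+i\omega)^2+|\mathbf k|^2$. We have $\Re\varkappa\geq1$, and hence $|K_0(\varkappa\rho)|\leq K_0(\rho)$. Since $H^3(\RR^4)\subset L^\infty$, we get for $t\leq0$
$$
|u_{n,p}(t,\mathbf x,\bz)|\lesssim A_{n,p}(\bz):=\int K_0(|\bz-\bz'|)\,\Vert F_{n,p}(\cdot,\bz')\Vert_{H^3(\RR^4)}\,d\bz'.
$$
We have $\int_{|\bz'|\lesssim1}K_0(|\bz-\bz'|)(|\bz'|+e^{-n})^{-2}d\bz'\lesssim n^2$. The Minkowski inequality gives, in the original scale,
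$$
\Big(\sum_pA_{n,p}(\bz)^2\Big)^{1/2}\lesssim An^2e^{(4-r)n}.
$$

The solution $u_{n,p}$ vanishes unless $t\geq-C$, that is, unless $d(x,x_p)\leq R:=T-n+C$. Changing from the Cartesian frame to the frame at $x$ is a boost of rapidity $d(x,x_p)$, which costs at most $e^{2R}$ on two-tensors. It remains to sum over $p$.

The convolution by the indicator function of a ball of radius $R$ has norm at most $C(1+R)e^R$ on $L^2(\HH)$. This is the classical bound of Herz. It follows from the Schur test with the positive function $x^3$, whose mean on a sphere of radius $\rho$ is its value at the centre times $\rho/\sinh\rho$. We conclude that
$$
\tau^4\Vert u\Vert_{L^2(\HH)}\lesssim A\sum_{n\leq T+C}n^2(1+|T-n|)\,e^{-(T-n)}e^{-rn}\lesssim AT^4e^{-rT}.
$$
\fin

The second lemma is a standard rigidity property. We follow the method of \cite{GL}.

\begin{Lemma}\label{hyp}
Let $j\geq2$. If $\fg-\fg_0$ is small enough in $H^{j+2}(\HH)$, there is a complete metric $\fg_\flat$ of curvature $-1$ such that $\Vert\fg_\flat-\fg\Vert_{H^{j+2}}\lesssim\Vert Ric(\fg)+2\fg\Vert_{H^j}$.
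\end{Lemma}

{\it Proof.} Put $\Phi(\fg',\fg):=Ric(\fg')+2\fg'-\frac12\mathcal L_V\fg'$, where $V$ is the DeTurck field of $\fg'$ relative to $\fg$. We have $\Phi(\fg,\fg)=Ric(\fg)+2\fg$. At $(\fg_0,\fg_0)$, the derivative with respect to $\fg'$ is $\frac12(\nabla^*\nabla+4)$ on the trace and $\frac12(\nabla^*\nabla-2)$ on the trace-free part. On trace-free symmetric two-tensors of $\HH$ we have $\nabla^*\nabla\geq3$, by Koiso's Bochner formula \cite{K}. So this derivative is an isomorphism from $H^{j+2}$ onto $H^j$.

The implicit function theorem gives $\fg_\flat$ with $\Phi(\fg_\flat,\fg)=0$ and the stated estimate. The Bianchi identity yields $(\nabla^*\nabla-Ric(\fg_\flat))V=0$. Since $Ric(\fg_\flat)<0$ and $V\in H^1$, we get $V=0$. So $\fg_\flat$ is Einstein, and in dimension three it has constant curvature. \fin

We return to a solution satisfying (\ref{boot}). We write $u=\cO(\theta^p\tau^r)$ if, for each fixed $j$ and for $N$ large,
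$$
|\theta^{-p}u|_j\lesssim\varepsilon_1\tau^{r-C_j\mu},\quad\text{with }C_j\text{ independent of }N.
$$
On the brane only tangential derivatives are counted. The exponents $p$ and $r$ add under products. The estimates are preserved by $Z$ and by multiplication by $\cS(1+\cF)$. Powers of $T$ are absorbed by $\tau^{-\mu}$. We shall use only finitely many values of $j$.

\begin{Proposition}\label{decay}
We have $\bW=\cO(\tau)$, $\bB=\cO(\theta\tau)$ and $\bE=\cO(\theta^2\tau)$. On the brane,
$$
\Vert\sigma^2Riem(h)\Vert_{L^2(\HH)}\lesssim\varepsilon_1\tau,\qquad\sigma^2Ric(h)=\cO(\tau^3).
$$
\end{Proposition}

{\it Proof. Step 1: behaviour near the brane.} By (\ref{h2}), (\ref{odey}) and (\ref{bv}), the functions $\bW$, $\dot\ba$, $\xi$ and $\Pi$ are $\cO(\tau^\delta)$. Let $\mathcal L$ denote any operator of the form $\cS(1+\cF)Z+\cS(1+\cF)$. Lemma \ref{tensor} gives
\begin{align}
\partial_y(\theta^{-1}\bB)&=\theta^{-1}\mathcal L\bE+\cO(\tau^{2\delta}),\label{s1}\\
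\theta\partial_y(\theta^{-2}\bE)&=\theta^{-1}\mathcal L\bB+\cO(\tau^{2\delta}),\label{s2}\\
\partial_y\bW_{abcd}&=\mathcal L\bB+\theta^{-1}*\bE+\cO(\theta\tau^{2\delta}).\label{s3}
\end{align}
The frames $(\mathsf u_A)$ and $(v_a,\mathsf n)$ differ by a boost of rapidity $\beta\sim2\tau$. So (\ref{gauss}) gives on the brane
\begin{equation}\label{tilt}
\theta^{-1}\bB=\cS\bW,\qquad-\sigma^2Ric(h)=\bE+\tau\cS\bB+\tau^2\cS\bW.
\end{equation}
We integrate (\ref{s1}) from $y=0$, and then (\ref{s2}) from $y=2$. Each integration costs only a factor $T$. We find
\begin{equation}\label{first}
\bB=\cO(\theta\tau^\delta),\qquad\bE=\cO(\theta^2\tau^\delta),\qquad\sigma^2Ric(h)=\cO(\tau^{2+\delta}).
\end{equation}

{\it Step 2: the graviton.} Let $\mathsf C$ be the Weyl tensor of $h$ and $Q$ its Bel--Robinson tensor. In dimension four, $Q$ is symmetric and trace free, $Q_{0000}\simeq|\mathsf C|^2$, and $\mathrm{div}\,Q=\mathsf C*\mathrm{div}\,\mathsf C$ (see \cite[Chapter 7]{CK}). Moreover $\mathrm{div}\,\mathsf C$ is linear in $\nabla Ric(h)$.

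The field $U=\sigma\partial_\sigma$ satisfies $\nabla U=\mathrm{Id}+\xi$. Let $\mathcal Q(\sigma)$ be the flux of $Q(\cdot,U,U,U)$ through the slice $\sigma=\mathrm{const}$. Then $\mathcal Q\simeq\sigma^2\Vert\sigma^2\mathsf C\Vert^2_{L^2(\HH)}$, and the divergence theorem gives
$$
\Big|\frac{d\mathcal Q}{dT}\Big|\lesssim\Vert\xi\Vert_{L^\infty}\mathcal Q+\mathcal Q^{1/2}\,\sigma\sum_{|I|\leq1}\Vert Z^I(\sigma^2Ric(h))\Vert_{L^2(\HH)}.
$$
By (\ref{first}) the coefficients are integrable in $T$. With (\ref{init}), we get $\mathcal Q^{1/2}\lesssim\varepsilon_1$. This proves the bound on $Riem(h)$, and by (\ref{gauss}) it bounds $\bW$ on the brane. We interpolate with $|\bW|_{N-1}\lesssim\varepsilon_1e^{\lambda T}$, and obtain
\begin{equation}\label{onbrane}
\bW|_{y=0}=\cO(\tau).
\end{equation}
We return to (\ref{s1}) with (\ref{tilt}), (\ref{first}) and (\ref{onbrane}). We find $\theta^{-1}\bB=\cO(\tau)+\cO(\theta\tau^\delta)$. Then (\ref{s2}) gives
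\begin{equation}\label{neumann}
\theta\partial_y(\theta^{-2}\bE)=\cO(\tau)\qquad\text{for }f\leq\zeta\leq2f.
\end{equation}

{\it Step 3: a flat wave equation.} We fix $T_1\in[T_0+1,T_*]$. By (\ref{gauss3}) and Lemma \ref{hyp}, the metric $\fg$ at time $T_1$ differs by $\cO(e^{-\delta T_1})$ from a hyperbolic metric $\fg_\flat$. We orthonormalize the $\Theta^i$ at time $T_1$ with respect to $\fg_\flat$. Let $\ba_\flat$ be the value of $\ba$ for the model (\ref{model}) built with $\fg_\flat$ and this coframe. We integrate $\dot\ba=\cO(\tau^\delta)$ in $y$, and then along the brane up to $T_1$. With (\ref{bv}), this gives
$$\ba-\ba_\flat=\cO(\tau^\delta)\qquad\text{for }T\leq T_1,$$
uniformly in $T_1$. The Sobolev norms of the orders we use are uniformly equivalent for $\fg_\flat$ and $\fg_0$.

Let $\partial_a$ be the covariant derivative of the flat metric $-d\tau^2+\tau^2\fg_\flat$. We identify tensors through their frame components. Then $\partial_a$ commutes with $\partial_\zeta$. By (\ref{first}), equations (\ref{b1})--(\ref{b3}) hold with $\partial$ in place of $\nabla$, up to errors $\tau^{-3}\cO(\theta\tau^{2\delta})$. We apply $\zeta^{-1}\partial_\zeta\zeta^{-1}$ to (\ref{b2}), and we eliminate $B$ by means of (\ref{b1}) and (\ref{b3}). For $\phi:=\zeta^{-2}E$, we obtain
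\begin{equation}\label{wave6}
\tau^6\left(\partial^a\partial_a+\zeta^{-1}\partial_\zeta\,\zeta\,\partial_\zeta\right)\phi=\cO(\theta^{-2}\tau^{2\delta}).
\end{equation}
The operator is the wave operator of $\RR^{1+5}$, acting on functions that are radial in $\bz$. Note that $\tau^4\phi=\theta^{-2}\bE$.

We now fill the region $|\bz|<f$. Let $\varsigma:[0,\infty[\,\to[1,\infty[$ be smooth and non-decreasing, equal to $1$ on $[0,1]$ and to the identity on $[2,\infty[$. We put
$$
\tilde\phi(\tau,x,\bz):=\phi\big(\tau,x,f\varsigma(|\bz|/f)\big).
$$
For $|\bz|\geq2f$, (\ref{wave6}) applies to $\tilde\phi$. For $|\bz|\leq2f$, (\ref{first}) gives $\tau^6\partial^a\partial_a\tilde\phi=\cO(\tau^\delta)$. In the same region, $\Delta_\bz\tilde\phi$ is $f^{-2}$ times a bounded combination of $\zeta\partial_\zeta\phi$ and $(\zeta\partial_\zeta)^2\phi$. So (\ref{neumann}) gives $\tau^6\Delta_\bz\tilde\phi=\tau^{-2}\cO(\tau)$. These bounds also hold after differentiation by $\tau\partial_\tau$ and along $\HH$. Since $2\delta>1$, we have in all of $\mathcal C$
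$$
\tau^6\square\tilde\phi=(|\bz|/\tau+\tau)^{-2}\,\cO(\tau).
$$
We multiply $\tilde\phi$ by a cut-off that vanishes near $T_0$ and is equal to $1$ for $T\geq T_0+1$. By (\ref{init}), this preserves the last estimate. Lemma \ref{flat} then gives, at time $T_1$,
$$
|\theta^{-2}\bE|_0\lesssim\varepsilon_1\tau^{1-C\mu},\qquad\text{with }C\text{ independent of }N.
$$
For $T\leq T_0+1$ this follows from (\ref{init}). So it holds on all of $[T_0,T_*]$.

{\it Step 4: conclusion.} We interpolate with $|\theta^{-2}\bE|_{N-1}\lesssim\varepsilon_1e^{(\lambda+2)T}$, and get $\bE=\cO(\theta^2\tau)$. We integrate (\ref{s1}) and then (\ref{s3}) from the brane, where (\ref{onbrane}) holds. This gives $\bB=\cO(\theta\tau)$ and $\bW=\cO(\tau)$. The bound on $Ric(h)$ follows from (\ref{tilt}). \fin

\section{Nonlinear Gravitational Waves}

We can now state and prove the stability of the Minkowski brane.

\begin{Theorem}\label{main}
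Let $k\geq4$ be an integer and let $0<\kappa<1/10$. There exist an integer $s$ and positive constants $T_0$, $\varepsilon_0$, $C$ with the following property. All admissible data on $\Sigma$ with $\varepsilon:=\varepsilon_s\leq\varepsilon_0$ have a smooth development $(\mathcal M,g)$ solving (\ref{ein}), (\ref{bc}). It is the union of an initial region, where $g$ is $C\varepsilon$-close to $g_0$ in $H^k$, and of the slab
$$
\mathcal M_\infty=[T_0,\infty[_T\times[0,2]_y\times\HH,
$$
where $g=\zeta^{-2}(d\zeta^2+g_\zeta)$ and the brane is $y=0$. Moreover:

(i) The solution converges to the Randall--Sundrum model. There is a complete hyperbolic metric $\fg_\infty$, with $\Vert\fg_\infty-\fg_0\Vert_{H^k}\leq C\varepsilon$, such that on $\mathcal M_\infty$
$$
\big|\tau^{-2}g_\zeta+dT^2-\fg_\infty\big|_k+|\bW|_k\leq C\varepsilon\,\tau^{1-\kappa}.
$$

(ii) The brane is future time-like and null geodesically complete. Its metric $h=-d\sigma^2+\sigma^2\fg(\sigma)$ satisfies $\Vert\fg(\sigma)-\fg_\infty\Vert_{H^k}\leq C\varepsilon\sigma^{-1+\kappa}$, and, in an orthonormal frame containing $\partial_\sigma$,
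$$
\Vert\sigma^2Riem(h)\Vert_{L^2(\HH)}\leq C\varepsilon\,\sigma^{-1},\qquad\Vert\sigma^2Ric(h)\Vert_{H^k(\HH)}\leq C\varepsilon\,\sigma^{-3+\kappa}.
$$

(iii) In $\mathcal M_\infty$, the causal past of the brane contains $\{y\leq1/2\}$ and does not meet $\{y\geq3/2\}$. Hence the horizon of the brane lies in the interior of the slab, where the metric is smooth and the Weyl tensor tends to zero.
\end{Theorem}

{\it Proof of Theorem \ref{main}.} We choose $N$ so large that Proposition \ref{decay} gives $|\bW|_0\lesssim\varepsilon_1\tau^{19/20}$, and that all the losses $C_j\mu$ needed below are less than $\kappa$. By (\ref{init}), the bounds (\ref{boot}) hold on $[T_0,T_0+2]$. Suppose that they hold on $[T_0,T_*]$. Propositions \ref{metric}, \ref{top} and \ref{decay} show that each of them holds with an additional factor $o(1)$. We fix $T_0$ so that these factors are at most $1/2$. We then fix $\varepsilon_0$ so that (\ref{init}) holds.

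Let $T_*$ be the supremum of the times up to which the solution exists in our gauge and satisfies (\ref{boot}). Suppose that it is finite. On $[T_0,T_*[$ the function $\theta$ is bounded below, so the fields $Z$ control all the derivatives. The metric is therefore bounded in $C^{s_0+2}$, and it is non-degenerate by (\ref{h3}). We apply Proposition \ref{local} on slices close to $T=T_*$. As in \cite{FS}, these slices are first bent, inside the known solution, so as to meet the brane orthogonally. The face $y=2$ is a space-like future boundary, so the solution extends to a neighbourhood of $\{T=T_*,\ 0\leq y\leq2\}$. The gauge extends too, because it is defined by ordinary differential equations and is uniformly non-degenerate. The norms in (\ref{boot}) are continuous, and they have been improved. This contradicts the definition of $T_*$. Hence $T_*=\infty$.

Proposition \ref{decay} now holds for all time, with $\varepsilon_1\leq C\varepsilon$. It gives the stated bounds on the curvature. We insert $\bW=\cO(\tau)$ in (\ref{odeT}), and find that $\xi$ and $\partial_T\ba$ are $\cO(\tau)$ on the brane. So $\ba|_{y=0}$ has a limit $\ba_\infty$, and (\ref{odey}) gives $\ba-\ba_\infty=\cO(\tau)$ in the bulk. By (\ref{gauss3}), the limit $\fg_\infty$ of $\fg(\sigma)$ is hyperbolic. Since $\tau^{-2}g_\zeta=\eta_{ab}\Theta^a\Theta^b$, this proves (i) and the estimates in (ii).

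The second fundamental form of the slices of the brane is $\sigma^{-1}(\mathrm{Id}+\xi)$, which is positive. Hence the derivative of $\sigma$ with respect to the affine parameter is non-increasing along every future causal geodesic of $h$. Since the slices are complete, an inextendible geodesic reaches all large values of $\sigma$. Its affine length is therefore infinite.

Finally we have
$$\theta^2g=\eta_{ab}\Theta^a\Theta^b+\big(dy-(y+\tanh\beta)\,dT\big)^2.$$
So every future causal curve satisfies $|dy/dT-y|\leq1+o(1)$. In particular $y$ increases along it as soon as $y\geq3/2$. On the other hand, the curves with $x$ constant and $dy/dT=y-3/4$ are time-like, and those issued from $y\leq1/2$ reach the brane. This proves (iii). \fin

We add two remarks. First, there are many admissible data. A perturbation that vanishes near the brane satisfies the corner conditions automatically. Such perturbations are provided by the localized deformations of the constraints in \cite{CS}, \cite{CD}. One applies them on a bounded open set that avoids the brane and extends beyond the free end of $\Sigma$, and one places the finite-dimensional obstruction outside $\Sigma$. The theorem does not require the data to vanish near the brane, nor to have a smooth conformal compactification.

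Second, assertion (ii) is a nonlinear form, in the critical case, of the localization of gravity proved for linear waves in \cite{B1} and \cite{B2}. Assertion (iii) shows that the singular horizons of \cite{CG} cannot develop from small regular data on $\Sigma$. To reach asymptotically flat data on the slice $t=0$, one would still have to construct the solution between that slice and a hyperboloid. This exterior problem remains open.

\begin{thebibliography}{99}

\bibitem{AM} L. Andersson, V. Moncrief, Future complete vacuum spacetimes, in {\it The Einstein equations and the large scale behavior of gravitational fields}, Birkh\"auser, 2004. arXiv:gr-qc/0303045.

\bibitem{AAG} D. Anninos, R. Arias, D. A. Galante, Umbilic observatories, arXiv:2610.40783.

\bibitem{B1} A. Bachelot, Wave propagation and scattering for the RS2 brane cosmology model, {\it J. Hyperbolic Differ. Equ.} 6 (2009). arXiv:0812.4197.

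\bibitem{B2} A. Bachelot, On the Klein-Gordon equation near a De Sitter brane, arXiv preprint, 2014.

\bibitem{CG} A. Chamblin, G. W. Gibbons, Supergravity on the brane, {\it Phys. Rev. Lett.} 84 (2000), 1090--1093.

\bibitem{CK} D. Christodoulou, S. Klainerman, {\it The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem{CD} P. T. Chru\'sciel, E. Delay, On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications, {\it M\'em. Soc. Math. Fr.} 94 (2003).

\bibitem{CS} J. Corvino, R. Schoen, On the asymptotics for the vacuum Einstein constraint equations, {\it J. Differential Geom.} 73 (2006), 185--217.

\bibitem{DR} M. Dafermos, I. Rodnianski, Lectures on black holes and linear waves, arXiv:0811.0354.

\bibitem{DS} P.-J. De Smet, Black holes on cylinders are not algebraically special, {\it Class. Quantum Grav.} 19 (2002), 4877--4896.

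\bibitem{FS} G. Fournodavlos, J. Smulevici, The initial boundary value problem in General Relativity: the umbilic case, arXiv:2104.08851.

\bibitem{F} H. Friedrich, On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure, {\it Comm. Math. Phys.} 107 (1986), 587--609.

\bibitem{GM} A. Garc\'ia-Parrado G\'omez-Lobo, J. M. Mart\'in-Garc\'ia, Spinor calculus on 5-dimensional spacetimes, arXiv:0905.2846.

\bibitem{GT} J. Garriga, T. Tanaka, Gravity in the Randall-Sundrum brane world, {\it Phys. Rev. Lett.} 84 (2000), 2778--2781.

\bibitem{GL} C. R. Graham, J. M. Lee, Einstein metrics with prescribed conformal infinity on the ball, {\it Adv. Math.} 87 (1991), 186--225.

\bibitem{K} N. Koiso, Non-deformability of Einstein metrics, {\it Osaka J. Math.} 15 (1978), 419--433.

\bibitem{RS} L. Randall, R. Sundrum, An alternative to compactification, {\it Phys. Rev. Lett.} 83 (1999), 4690--4693.

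\bibitem{SSM} M. Sasaki, T. Shiromizu, K. Maeda, Gravity, stability and energy conservation on the Randall-Sundrum brane-world, arXiv:hep-th/9912233.

\bibitem{Su} Y. L. Su, Global existence of an initial boundary value problem for the Einstein equation via a Hamiltonian approach, arXiv:2611.20532.

\bibitem{T} T. Tanaka, Asymptotic behavior of perturbations in Randall-Sundrum brane-world, arXiv:hep-ph/0006052.

\bibitem{WY} J. Wang, W. Yuan, Global stability of the open Milne spacetime, arXiv:2307.04405.

\end{thebibliography}

\end{document}
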